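# Existential Presburger Arithmetic with Divisibility is NEXPTIME-Complete

Claude

*Autonomous unpublished manuscript*

**Abstract.** Existential Presburger arithmetic with divisibility extends linear integer constraints with atoms stating that one linear term divides another. Its satisfiability problem was proved decidable in the 1970s and placed in NEXPTIME in 2015. We prove the matching lower bound, which holds already for conjunctions of atoms $x=1$, $x+y=z$ and $x\mid y$ over the natural numbers. In particular, the problem is not in NP. The proof has two parts. First, short divisibility formulae can execute arithmetic programs on numbers with exponentially many digits. Second, such programs can guess and verify a strategy in an NEXPTIME-complete variant of countdown games. It follows that reachability in parametric one-counter automata is NEXPTIME-complete, and that solving word equations with length constraints is NEXPTIME-hard.

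## 1. Introduction

Linear arithmetic over the integers is a basic tool in the verification of systems with counters. It does not suffice when a counter is updated by an unknown amount: a loop which subtracts a parameter $x$ can take the counter from $y$ to $0$ only if $x$ divides $y$. Such conditions belong to Presburger arithmetic with divisibility. The full first-order theory is undecidable [Rob49], but its existential fragment, EPAD, was shown to be decidable by Bel'tyukov [Bel76] and Lipshitz [Lip78]. This fragment underlies decision procedures for parametric one-counter automata [HKOW09] and for classes of word equations with length constraints [LM18].

The subject of this paper is the complexity of EPAD. Lipshitz [Lip81] proved that satisfiability is NP-hard, and that it is in NP when the number of divisibility atoms is fixed. The latter bound was for some time quoted as holding in general. Lechner, Ouaknine and Worrell [LOW15] pointed out the discrepancy and proved an NEXPTIME upper bound, leaving the exact complexity open. The strongest lower bound of which we are aware is PP-hardness, from a recent preprint of Barros, Cadilhac and Pérez [BCP26]. We close the gap by showing that the upper bound is tight.

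Our starting point is the *countdown games* of Jurdziński, Laroussinie and Sproston [JLS08], introduced to prove lower bounds for probabilistic timed automata. In these games two players decrease a binary counter, and a claim about its value is checked by counting down to exactly zero. The feature which we exploit is that the rules are the same at every counter value. A winning strategy can therefore be described by one set of counter values per state, subject to a few conditions built from shifts, unions and intersections. When a set is stored in the digits of a number, a shift is a multiplication. The task is then to make a short formula multiply very long numbers, and guess numbers all of whose digits are $0$ or $1$.

**Table 1.** Complexity results

| Problem | Earlier bounds | This paper |
|---|---|---|
| EPAD satisfiability | PP-hard, in NEXPTIME | NEXPTIME-complete |
| Reachability in parametric one-counter automata | as for EPAD | NEXPTIME-complete |
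| Word equations with length constraints | PP-hard | NEXPTIME-hard |

We define the logic in Section 2, and a class of loop-free arithmetic programs in Section 3. In Section 4 we translate these programs into EPAD. The first step there, multiplication by a doubly exponential constant using a formula of polynomial size, has a counterpart in [BCP26]. We prove the version that we need, and extend it to products of two unknowns.

In Section 5 we show that acceptance of arithmetic programs is NEXPTIME-complete. To guess a set we adapt the quadratic congruences of Manders and Adleman [MA78]. In our setting their coefficients are too long to be written down, so the program computes them, using the power of integer division discovered by Bertoni, Mauri and Sabadini [BMS85]. Ordinary countdown games then give EXPTIME-hardness, and an extension with *conflicts* between states gives NEXPTIME-hardness. Section 6 contains the two applications. Table 1 summarizes the results. All hardness results are for polynomial-time many-one reductions.

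## 2. Presburger Arithmetic with Divisibility

### 2.1. Preliminaries

We write $\mathbb N=\{0,1,2,\dots\}$ and $[N]=\{0,\dots,N-1\}$. We put $B_j=2^{2^j}$, so that $B_0=2$ and $B_{j+1}=B_j^2$. For a finite set $A\subseteq\mathbb N$, let $A+d=\{i+d : i\in A\}$. The *code* of $A$ in base $t\ge 2$ is
$$\langle A\rangle_t=\sum_{i\in A}t^i .$$
If $A\subseteq[N]$, then $\langle A\rangle_t<t^N$.

The lower bound uses three standard results.

* **(R1)** The following *tiling problem* is NEXPTIME-complete [Pap94, Chapter 20]. The input is a finite set $\Theta$ of tiles, a tile $t_0\in\Theta$, relations $\mathit{Hor},\mathit{Ver}\subseteq\Theta^2$, and a number $W\ge1$ in binary. The question is whether there is a map $\tau:[W]^2\to\Theta$ with $\tau(0,0)=t_0$, with $(\tau(x,y),\tau(x+1,y))\in\mathit{Hor}$ whenever $x<W-1$, and with $(\tau(x,y),\tau(x,y+1))\in\mathit{Ver}$ whenever $y<W-1$.
* **(R2)** Let $L\subseteq\{0,1\}^*$ be in PSPACE. From $1^n$ one can compute in polynomial time a prenex quantified Boolean formula with $n$ free variables which holds exactly for the words of $L$ of length $n$. This is the construction which proves PSPACE-hardness of quantified Boolean formulae [SM73].
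* **(R3)** The sum and the product of a list of binary numbers, and the integer quotient of two binary numbers, are computable in logarithmic space [CDL01, HAB02]. Functions computable in logarithmic space are closed under composition.

### 2.2. Syntax and semantics

**Definition 2.1.** An *EPAD formula* is a Boolean combination of atoms $f\le g$ and $f\mid g$, where $f$ and $g$ are linear polynomials with integer coefficients written in binary. The atom $f\mid g$ holds if $g=kf$ for some integer $k$. The formula is *satisfiable* if some assignment of integers to its variables makes it true.

**Definition 2.2.** A *system* is a conjunction of atoms of the forms
$$x=1,\qquad x+y=z,\qquad x\mid y,$$
whose variables range over $\mathbb N$. It is *proper* if, in every solution, the left-hand side of every divisibility atom is positive.

Satisfiability of systems is a special case of EPAD satisfiability. When writing systems we use short sums, small constants, and the relations $\le$ and $<$. Each use expands into a constant number of atoms; for instance, $x\le y$ stands for $x+z=y$ with $z$ fresh. When we name a system, as in $\mathsf{S}(x,y)$, all variables other than those displayed are fresh in each copy and are read existentially.

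**Example 2.3.** Consider the proper system
$$\mathsf{Big}(a,b):\qquad 1\le b\ \wedge\ a\mid b\ \wedge\ (a+1)\mid b .$$
Consecutive numbers are coprime, so every solution has $a\ge1$ and $b\ge a(a+1)>a^2$. Conversely, $b=a(a+1)$ is a solution for every $a\ge 1$. This use of consecutive divisors goes back to Robinson [Rob49]. It bounds $b$ from below only.

*Complexity of EPAD.* We rely on the following upper bound.

**Theorem 2.4** ([LOW15]). EPAD satisfiability is in NEXPTIME.

## 3. Arithmetic Programs

Our reduction passes through the following model.

**Definition 3.1.** An *arithmetic program* is a finite sequence of instructions of the forms
$$x:=1,\qquad x:=y+z,\qquad x:=y-z,\qquad x:=y\cdot z,\qquad x:=y\ \mathrm{div}\ z,$$
$$\mathbf{guess}\ x\le y,\qquad \mathbf{assert}\ y=z .$$
Here $x$ is a new register, and $y,z$ are registers set by earlier instructions. Registers hold natural numbers, and $y\ \mathrm{div}\ z=\lfloor y/z\rfloor$. A guess gives $x$ any value from $0$ to $y$. An execution *fails* at a negative difference, a division by zero or a false assertion. Otherwise it is *successful*. The program *accepts* if it has a successful execution.

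The remainder $y\bmod z$ takes three instructions. For a fixed exponent $e$, the power $y^e$ takes $O(\log(e+2))$ instructions, by repeated squaring. We use both as abbreviations.

**Example 3.2.** A program can compute $F=B_j+1$ using $j$ squarings, guess $x\le F$ and $y\le F$, and assert $(x+2)(y+2)=F$. It has $j+O(1)$ instructions, and accepts exactly when the $j$th Fermat number is composite.

**Lemma 3.3.** In every execution of a program with $\ell$ instructions, all values are less than $B_\ell$. Hence acceptance of arithmetic programs is in NEXPTIME.

*Proof.* We show by induction that a value produced by instruction $i$ is at most $B_{i-1}$. The first instruction produces $1$. For $i\ge2$ the operands are at most $B_{i-2}$, so the result is at most $\max(2B_{i-2},B_{i-2}^2)=B_{i-1}$. All values therefore have at most $2^\ell$ bits, and an execution can be guessed and checked in exponential time. ∎

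## 4. Simulating Arithmetic Programs with Divisibility

In this section we translate arithmetic programs into systems. The only real obstacle is multiplication. We treat multiplication by the constants $B_j$ first, and then derive the general case.

### 4.1. Multiplication by large constants

The next lemma says that one sufficiently large pair with ratio $B$ can certify that other pairs have ratio $B$.

**Lemma 4.1.** Let $B,u,v,x,y\in\mathbb N$ satisfy $v=Bu$, $u>Bx$ and $u>y$. Then $(u+x)\mid(v+y)$ if and only if $y=Bx$.

*Proof.* We have $v+y=B(u+x)+(y-Bx)$, and $|y-Bx|\le\max(y,Bx)<u\le u+x$. ∎

Multiplying by $B_{j+1}$ amounts to multiplying twice by $B_j$. By Lemma 4.1, one copy of the system for $B_j$ can serve both multiplications. Fischer and Rabin [FR74] achieve a similar saving in Presburger arithmetic by means of universal quantifiers.

**Proposition 4.2.** From $1^j$ one can construct in polynomial time a proper system $\mathsf{Scale}_j(x,z)$ which is satisfiable, for given $x,z\in\mathbb N$, if and only if $z=B_jx$.

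*Proof.* First define
$$\mathsf{Large}_j(w):\qquad h_0=2\ \wedge\ \bigwedge_{i<j}\mathsf{Big}(h_i,h_{i+1})\ \wedge\ h_j\le w .$$
By Example 2.3, this system forces $w\ge B_j$, and it is satisfiable for all sufficiently large $w$.

Let $\mathsf{Scale}_0(x,z)$ be $x+x=z$, and let $\mathsf{Scale}_{j+1}(x,z)$ be
$$\mathsf{Large}_j(w)\ \wedge\ x+y+z\le w\ \wedge\ \mathsf{Big}(w,u)\ \wedge\ \mathsf{Scale}_j(u,v)\ \wedge\ (u+x)\mid(v+y)\ \wedge\ (u+y)\mid(v+z).$$
We prove correctness by induction on $j$, the case $j=0$ being immediate.

In a solution of $\mathsf{Scale}_{j+1}(x,z)$ we have $v=B_ju$, by the induction hypothesis. We also have $u>w^2$ and $w\ge\max(B_j,x,y,z)$, so $u$ exceeds each of $B_jx$, $B_jy$, $y$ and $z$. Two applications of Lemma 4.1 give $y=B_jx$ and $z=B_jy$. Hence $z=B_{j+1}x$.

Conversely, let $z=B_{j+1}x$. Put $y=B_jx$, choose $w\ge x+y+z$ for which $\mathsf{Large}_j(w)$ is satisfiable, and put $u=w(w+1)$ and $v=B_ju$. Then every conjunct can be satisfied.

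The system $\mathsf{Scale}_{j+1}$ consists of one copy of $\mathsf{Scale}_j$ and $O(j+1)$ further atoms, so the number of atoms grows quadratically. The system is proper because $\mathsf{Big}$ is proper and $u\ge1$. ∎

### 4.2. Multiplication of bounded unknowns

**Proposition 4.3.** From $1^j$ one can construct in polynomial time a proper system $\mathsf{Mult}_j(x,y,z)$ which is satisfiable, for given $x,y,z\in\mathbb N$, if and only if $x,y,z<B_j$ and $z=xy$.

*Proof.* Let $\mathsf{Mult}_j(x,y,z)$ be the conjunction of
$$\mathsf{Scale}_j(1,b),\qquad x<b,\qquad y<b,\qquad z<b,$$
$$\mathsf{Scale}_{j+2}(1,C),\qquad \mathsf{Scale}_{j+2}(x,X),\qquad p+y=C,\qquad q+z=X,\qquad p\mid q .$$
In every solution, $b=B_j$, $C=b^4$, $p=C-y$, and
$$q=Cx-z=px+(xy-z).$$
Thus $p$ divides $xy-z$. Since $|xy-z|<b^2\le b^4-b<p$, we obtain $z=xy$. The same inequality shows that $p>0$.

Conversely, if $x,y,z<B_j$ and $z=xy$, then $p=B_j^4-y$ and $q=px$ are natural numbers which satisfy the last three atoms. ∎

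**Theorem 4.4.** From an arithmetic program one can construct in polynomial time a proper system which is satisfiable if and only if the program accepts.

*Proof.* Let the program have $\ell$ instructions. We use one variable for each register, and take the conjunction of the following translations.

| Instruction | Translation |
|---|---|
| $x:=1$ | $x=1$ |
| $x:=y+z$ | $y+z=x$ |
| $x:=y-z$ | $x+z=y$ |
| $x:=y\cdot z$ | $\mathsf{Mult}_\ell(y,z,x)$ |
| $x:=y\ \mathrm{div}\ z$ | $\mathsf{Mult}_\ell(x,z,p)\wedge p\le y\wedge y<p+z$, with $p$ fresh |
| $\mathbf{guess}\ x\le y$ | $x\le y$ |
| $\mathbf{assert}\ y=z$ | $y\le z\wedge z\le y$ |

Every solution describes a successful execution. Note that the translation of a division has no solution when $z=0$. Conversely, a successful execution gives a solution, because by Lemma 3.3 all registers, and all the auxiliary values $p\le y$, are less than $B_\ell$. ∎

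## 5. Solving Countdown Games with Arithmetic Programs

We now prove that acceptance of arithmetic programs is NEXPTIME-hard. There are three steps. We show that a short program can compute very long constants of a general kind. We use two such constants to guess an arbitrary subset of an exponentially long interval. We then use guessed sets to describe strategies in countdown games.

### 5.1. Computing large constants

That multiplication and integer division suffice to simulate polynomial space is due to Bertoni, Mauri and Sabadini [BMS85]. We give a full proof of the form that we need. It rests on two identities, one for changing the base of a code and one for intersecting sets.

**Lemma 5.1.** Let $M\ge2$ and $A,A'\subseteq[M]$.

1. If $\sigma\ge2$ and $T\ge\sigma^{M+1}$, then $\langle A\rangle_\sigma=\langle A\rangle_T\bmod(T-\sigma)$.
2. If $t\ge2$ and $\sigma=t^{M+1}$, then
$$\langle A\cap A'\rangle_t=\Big(\big(\langle A\rangle_{t\sigma}\cdot\langle A'\rangle_{\sigma^{M-1}}\big)\bmod(\sigma^M-1)\Big)\bmod\sigma .$$

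*Proof.* For (1), the two codes are congruent modulo $T-\sigma$, and $0\le\langle A\rangle_\sigma<\sigma^M\le T-\sigma$.

For (2), the product equals $\sum_{i\in A,\,j\in A'}t^i\sigma^{\,i+(M-1)j}$. Modulo $\sigma^M-1$, exponents of $\sigma$ may be reduced modulo $M$. The product is therefore congruent to $\sum_{r<M}c_r\sigma^r$, where
$$c_r=\sum_{\substack{i\in A,\ j\in A'\\ i-j\equiv r\ (\mathrm{mod}\ M)}}t^i .$$
Given $r$ and $i$, at most one $j$ contributes, so $c_r<t^M\le\sigma-2$. Hence $\sum_r c_r\sigma^r<\sigma^M-1$, and this sum is the remainder of the product. Its remainder modulo $\sigma$ is $c_0=\langle A\cap A'\rangle_t$. ∎

**Proposition 5.2.** Let $(a_n)_{n\ge1}$ be a sequence of natural numbers such that the binary expansion of $a_n$ is computable in logarithmic space from the word $1^{2^n}$. Then from $1^n$ one can construct in polynomial time an arithmetic program without guesses whose execution is successful and computes $a_n$.

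*Proof.* The output of a logarithmic-space machine has polynomial length. So there is an integer constant $\kappa\ge1$ such that $a_n$ has at most $2^r$ bits, where $r=\kappa n$. Given $1^n$ and $i$ in binary, bit $i$ of $a_n$ can be found in polynomial space: simulate the machine, keep its input position in binary, and count its output symbols without storing them.

Applying (R2), and fixing the input bits which encode $1^n$, we obtain in polynomial time a formula
$$Q_ry_r\cdots Q_{m-1}y_{m-1}\ \psi(y_0,\dots,y_{m-1})$$
which is true exactly when bit $\sum_{k<r}y_k2^k$ of $a_n$ is $1$. We may assume that $\psi$ is built from literals by $\wedge$ and $\vee$. Put $M=2^m$, and identify an assignment with the number $\sum_k y_k2^k$.

We evaluate the formula from the inside out, as a list $A_1,\dots,A_\ell$ of subsets of $[M]$. The list begins with the sets of satisfying assignments of the subformulae of $\psi$. We then eliminate $y_k$ for $k=m-1,\dots,r$. If $A\subseteq[2^{k+1}]$ is the current set, we append its two *halves*
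$$A\cap[2^k]\qquad\text{and}\qquad\{i\in\mathbb N : i+2^k\in A\},$$
followed by their union if $Q_k=\exists$, or their intersection if $Q_k=\forall$. The length $\ell$ is polynomial in $n$. The last set consists of the positions of the ones in $a_n$, so $\langle A_\ell\rangle_2=a_n$.

The program first computes the bases $t_\ell=2$ and $t_{h-1}=t_h^{M^4}$, using $4m$ squarings for each. It then computes $\langle A_h\rangle_{t_h}$ for $h=1,\dots,\ell$ in turn.

Fix $h$ and write $t=t_h$. Every earlier set is available in a base which is at least $t^{M^4}\ge(t^{M^2})^{M+1}$. By Lemma 5.1(1), we can obtain its code in any computed base between $2$ and $t^{M^2}$. There are four cases.

* *Literals.* The set for $\neg y_k$ has code
$$\frac{t^{2^k}-1}{t-1}\cdot\frac{t^M-1}{t^{2^{k+1}}-1},$$
and the code of the set for $y_k$ is $t^{2^k}$ times this number.
* *Intersections.* We apply Lemma 5.1(2). The required bases are $t^{M+2}$ and $t^{M^2-1}$, and both lie between $2$ and $t^{M^2}$.
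* *Unions.* We use $\langle A\cup A'\rangle_t=\langle A\rangle_t+\langle A'\rangle_t-\langle A\cap A'\rangle_t$.
* *Halves.* Their codes are $\langle A\rangle_t\bmod t^{2^k}$ and $\langle A\rangle_t\ \mathrm{div}\ t^{2^k}$.

Each case takes $O(m)$ instructions, none of which fails. ∎

### 5.2. Guessing a set

A guess produces a number with arbitrary digits, whereas we need digits $0$ and $1$ only. As in [MA78], we obtain many independent binary choices from a single quadratic congruence modulo a product of prime powers.

**Proposition 5.3.** Let $n\ge1$ and $N=2^n$. From $1^n$ one can construct in polynomial time an arithmetic program with a register $y$ whose values, over all successful executions, are exactly the codes $\langle A\rangle_4$ with $A\subseteq[N]$.

*Proof.* Let $p_0<\dots<p_{N-1}$ be the first $N$ odd primes. Define the integers
$$m_i=p_i^{2N},\qquad K=\prod_{i<N}m_i,\qquad \theta_i=\Big\lceil\frac{4^i\,m_i}{4^N}\Big\rceil\cdot\frac{K}{m_i},\qquad H=\sum_{i<N}\theta_i .$$
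By Chebyshev's estimate the primes $p_i$ have $O(\log N)$ bits. Trial division therefore lists them in logarithmic space from $1^N$. From this list, $K$ and $H$ are obtained in a constant number of stages, each of which applies an operation from (R3) polynomially many times to results of earlier stages. Hence $K$ and $H$ are computable in logarithmic space from $1^N$, and Proposition 5.2 gives programs for them.

Our program computes $K$, $H$ and $4^N$, and continues as follows:
$$\mathbf{guess}\ e\le K;\qquad \mathbf{assert}\ (e\cdot e-e)\bmod K=0;\qquad y:=\big(4^N\cdot((e\cdot H)\bmod K)\big)\ \mathrm{div}\ K .$$

The numbers $e$ and $e-1$ are coprime, and the $m_i$ are powers of distinct primes. So the assertion holds if and only if $e$ is congruent to $0$ or $1$ modulo each $m_i$. In that case let
$$A=\{i\in[N] : e\equiv1\ (\mathrm{mod}\ m_i)\}.$$
By the Chinese remainder theorem, every subset of $[N]$ arises from some $e<K$. It remains to show that $y=\langle A\rangle_4$.

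Put $\theta_A=\sum_{i\in A}\theta_i$. Since $\theta_i$ is a multiple of $K/m_i$, the number $e\theta_i$ is congruent modulo $K$ to $\theta_i$ if $i\in A$, and to $0$ otherwise. Hence $eH\equiv\theta_A\pmod K$.

Next, $m_i\ge9^N\ge N4^N$, so the definition of $\theta_i$ gives
$$4^i\ \le\ \frac{4^N\theta_i}{K}\ <\ 4^i+\frac{4^N}{m_i}\ \le\ 4^i+\frac1N .$$
Summing over $i\in A$, we obtain
$$\langle A\rangle_4\ \le\ \frac{4^N\theta_A}{K}\ <\ \langle A\rangle_4+1\ \le\ 4^N ,$$
which holds also for $A=\emptyset$. In particular $\theta_A<K$, and thus $(eH)\bmod K=\theta_A$. The first two inequalities now give $y=\langle A\rangle_4$. ∎

### 5.3. Countdown games with conflicts

We extend the games of [JLS08] in two ways. A move may offer transitions of different durations, which is only a convenience. More importantly, some pairs of states must not be reachable with the same counter value.

**Definition 5.4.** A *countdown game with conflicts* consists of:

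* a finite set $S$ of states;
* for each $s\in S$, a finite set $\mathit{Mv}(s)$ of *moves*, each of which is a nonempty finite set of pairs $(d,s')$ with a *duration* $d\ge1$ and $s'\in S$;
* a set of *conflicts*, each of which is a pair of distinct states;
* an initial configuration $(\bar s,c)\in S\times\mathbb N$.

All numbers are written in binary. In a configuration $(s,0)$, player 1 wins. In a configuration $(s,k)$ with $k>0$, player 1 selects a move in $\mathit{Mv}(s)$ whose durations are all at most $k$, and loses if there is none. Player 2 selects a pair $(d,s')$ from that move, and play continues from $(s',k-d)$.

A strategy of player 1 is *conflict-free* if there is no conflict $\{s,s'\}$ and no $k$ such that $(s,k)$ and $(s',k)$ each occur in some play consistent with the strategy.

The games of [JLS08] are the special case with no conflicts, in which a move consists of all the transitions of one duration from a state. Deciding the winner in that case is EXPTIME-complete [JLS08].

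**Lemma 5.5.** Let $N>c$. Player 1 has a conflict-free winning strategy if and only if there are sets $R_s\subseteq[N]$, for $s\in S$, such that:

1. $c\in R_{\bar s}$;
2. for every $s\in S$,
$$R_s\ \subseteq\ \{0\}\ \cup\bigcup_{\mu\in\mathit{Mv}(s)}\ \bigcap_{(d,s')\in\mu}(R_{s'}+d);$$
3. $R_s\cap R_{s'}=\emptyset$ for every conflict $\{s,s'\}$.

*Proof.* Given such a strategy, let $R_s$ be the set of all $k$ for which $(s,k)$ occurs in a consistent play. Conditions (1) and (3) are immediate. Condition (2) is witnessed by a move which the strategy selects at $(s,k)$.

Conversely, suppose that the sets are given. At $(s,k)$ with $k\in R_s$ and $k>0$, player 1 selects a move supplied by (2). For each of its pairs $(d,s')$ we have $k-d\in R_{s'}$, and in particular $d\le k$. All plays thus stay within the given sets, and they reach $0$ because durations are positive. By (3), the strategy is conflict-free. ∎

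**Theorem 5.6.** Deciding whether player 1 has a conflict-free winning strategy is NEXPTIME-complete.

*Proof.* For membership, guess the sets of Lemma 5.5 with $N=c+1$. For hardness, we reduce from the tiling problem (R1). We represent the cell $(x,y)\in[W]^2$ by the counter value
$$k(x,y)=W^2-Wy-x .$$
This is a bijection onto $\{1,\dots,W^2\}$. Since $k(x,y)-1=W(W-1-y)+(W-1-x)$, we have
$$x=W-1\iff W\mid k(x,y)-1,\qquad\quad y=W-1\iff k(x,y)-1<W. \tag{$*$}$$

At each cell, player 1 names the tiles of the two neighbouring cells, or claims that a neighbour lies outside the grid. Such a claim is verified by counting down to zero, in the manner of the checking gadgets of [JLS08]. We use two gadgets.

* The state $\mathit{col}$ has the single move $\{(W,\mathit{col})\}$.
* Let $b_0=W$ and $b_{j+1}=\lceil b_j/2\rceil$, stopping at the first index $m$ with $b_m=1$. For $j<m$ put $d_j=b_j-b_{j+1}$, so that $1\le d_j\le b_{j+1}$. For $0\le j\le m$, the state $\mathit{row}_j$ has the moves $\{(d_i,\mathit{row}_{i+1})\}$ for $j\le i<m$.

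The remaining states are the tiles. A tile $t$ has all the moves $\{h,v\}$ with
$$h\in\{(1,t') : (t,t')\in\mathit{Hor}\}\cup\{(1,\mathit{col})\},$$
$$v\in\{(W,t') : (t,t')\in\mathit{Ver}\}\cup\{(1,\mathit{row}_0)\}.$$
The conflicts are the pairs of distinct tiles, and the initial configuration is $(t_0,W^2)$. The construction takes polynomial time. We apply Lemma 5.5 with $N=W^2+1$.

Suppose that $\tau$ is a tiling. Let $R_t=\{k(x,y) : \tau(x,y)=t\}$, let $R_{\mathit{col}}$ be the set of multiples of $W$ in $[N]$, and let $R_{\mathit{row}_j}=[b_j]$. Conditions (1) and (3) hold, and so does condition (2) for $\mathit{col}$. For $\mathit{row}_j$ and $0<k<b_j$, take $i\ge j$ with $b_{i+1}\le k<b_i$; then $0\le k-d_i<b_{i+1}$, as required. For the tile at $(x,y)$, choose $h$ and $v$ according to the neighbouring tiles where these exist, and enter the corresponding gadget otherwise. By $(*)$, this move witnesses (2).

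Conversely, suppose that sets satisfying (1)–(3) are given. By induction on the counter value, $R_{\mathit{col}}$ contains only multiples of $W$. By downward induction on $j$, we have $R_{\mathit{row}_j}\subseteq[b_j]$: the state $\mathit{row}_m$ has no moves, and a positive element of $R_{\mathit{row}_j}$ is less than $d_i+b_{i+1}=b_i\le b_j$ for some $i\ge j$.

Now let $k(x,y)\in R_t$ for a tile $t$, and let $\{h,v\}$ be a move supplied by (2). If $x<W-1$, then $(*)$ excludes $h=(1,\mathit{col})$. Hence $k(x+1,y)\in R_{t'}$ for some $t'$ with $(t,t')\in\mathit{Hor}$. Likewise, if $y<W-1$, then $k(x,y+1)\in R_{t'}$ for some $t'$ with $(t,t')\in\mathit{Ver}$. Starting from $k(0,0)\in R_{t_0}$, we find that every cell receives a tile. By (3) this tile is unique, and so the resulting map is a tiling. ∎

We can now express the conditions of Lemma 5.5 by a program.

**Theorem 5.7.** Acceptance of arithmetic programs is NEXPTIME-complete.

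*Proof.* Membership is Lemma 3.3. For hardness, take a countdown game with conflicts, and let $n\ge1$ be least such that $N=2^n>c$. We store subsets of $[N]$ by their codes in base $4$, omitting the subscript. To *guess a set* means to run a fresh copy of the program of Proposition 5.3. Each of the following operations takes polynomially many instructions.

* *Singletons.* The code of $\{k\}$ is $4^k$.
* *Shifts.* The code of $(A+d)\cap[N]$ is $(4^d\cdot\langle A\rangle)\bmod4^N$.
* *Intersection and union.* Given $A$ and $A'$, guess sets $I$ and $D$, and assert
$$\langle A\rangle+\langle A'\rangle=2\langle I\rangle+\langle D\rangle .$$
On both sides the coefficient of each power of $4$ is at most $3$, so the equation holds exactly when it holds digit by digit. Its unique solution is that $I=A\cap A'$ and $D$ is the symmetric difference of $A$ and $A'$. The code of $A\cup A'$ is then $\langle I\rangle+\langle D\rangle$.
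* *Inclusion and disjointness.* These are tested by asserting $\langle A\cap A'\rangle=\langle A\rangle$ and $\langle A\cap A'\rangle=0$, respectively.

The program guesses a set $R_s$ for every state $s$, and tests conditions (1)–(3) of Lemma 5.5 with these operations. Truncating the shifts to $[N]$ does not affect condition (2), because $R_s\subseteq[N]$. The program is constructed in polynomial time, and it accepts if and only if player 1 has a conflict-free winning strategy. Theorem 5.6 completes the proof. ∎

Our main result follows.

**Theorem 5.8.** EPAD satisfiability is NEXPTIME-complete. Hardness holds already for proper systems of atoms $x=1$, $x+y=z$ and $x\mid y$ over $\mathbb N$.

*Proof.* The upper bound is Theorem 2.4. The lower bound follows from Theorems 5.7 and 4.4. ∎

The nondeterministic time hierarchy theorem gives $\mathrm{NP}\ne\mathrm{NEXPTIME}$ [Coo73], so the next statement is unconditional.

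**Corollary 5.9.** EPAD satisfiability is not in NP.

## 6. Parametric One-Counter Automata and Word Equations

Divisibility has known encodings in several other formalisms. We transfer Theorem 5.8 to two of them, including the short encodings for completeness.

A *parametric one-counter automaton* has finitely many control states, a counter ranging over $\mathbb N$, and a finite set of parameters. A transition adds or subtracts a constant or a parameter, or tests the counter for zero. The *reachability problem* asks whether the parameters can be given values in $\mathbb N$ so that one given configuration is reachable from another.

**Corollary 6.1.** Reachability in parametric one-counter automata is NEXPTIME-complete. Hardness holds even if the control graph is a path with self-loops.

*Proof.* Haase et al. [HKOW09] reduce the problem to EPAD satisfiability in nondeterministic polynomial time. With Theorem 2.4, this gives membership in NEXPTIME.

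For hardness we use an encoding in the style of [HKOW09]. Given a system, we take its variables as parameters, and concatenate one segment for each atom. Every segment starts with counter value $0$ and ends with a zero test.

* For $x=1$, the segment adds $x$ and subtracts $1$.
* For $x+y=z$, it adds $x$, adds $y$ and subtracts $z$.
* For $x\mid y$, it adds $y$ and enters a state with a self-loop which subtracts $x$.

A segment can be traversed exactly when its atom holds. The end of the path is therefore reachable with counter value $0$, for some parameter values, if and only if the system is satisfiable. ∎

An instance of *word equations with length constraints* is a conjunction of equations between words over letters and variables, together with linear constraints on the lengths of the variables.

**Corollary 6.2.** Satisfiability of word equations with length constraints over the alphabet $\{a,b\}$ is NEXPTIME-hard.

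*Proof.* Take a proper system, and represent each variable $x$ by the length of a word variable $Z_x$. The atoms $x=1$ and $x+y=z$ become length constraints. For each atom $x\mid y$, take fresh word variables $U,V$, and require
$$Ua=aU,\qquad VbU=bUV,\qquad |U|+1=|Z_x|,\qquad |V|=|Z_y| .$$
The first equation says that $U\in a^*$. The word $bU$ then contains exactly one $b$, so it is not a proper power. Two words commute exactly when they are powers of a common word, and so the second equation says that $V\in(bU)^*$. Suitable $U$ and $V$ thus exist if and only if $|Z_x|$ is a positive divisor of $|Z_y|$. Since the system is proper, satisfiability is preserved. ∎

## 7. Conclusion

Satisfiability in existential Presburger arithmetic with divisibility is NEXPTIME-complete, and so is reachability in parametric one-counter automata. Countdown games suit this setting because an exponentially large strategy can be verified by polynomially many operations on whole sets of counter values, and divisibility can express each of these operations.

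Our systems use the order of the natural numbers, both to bound products and to define remainders. We have not determined the complexity of conjunctions of divisibilities over $\mathbb Z$ with no order constraints. It would also be interesting to know how the complexity grows with the number of divisibility atoms, between the NP bound of [Lip81] for a fixed number and the general bound obtained here.

## References

[BCP26] I. Barros, M. Cadilhac, G. A. Pérez. Algebraic circuits over sum and shift and existential Presburger arithmetic with divisibility. Preprint, 2026. (Cited from memory; no proof above depends on it.)

[Bel76] A. P. Bel'tyukov. Decidability of the universal theory of natural numbers with addition and divisibility. *Zap. Nauchn. Sem. LOMI* 60, 1976.

[BMS85] A. Bertoni, G. Mauri, N. Sabadini. Simulations among classes of random access machines and equivalence among numbers succinctly represented. *Annals of Discrete Mathematics* 25, 1985.

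[CDL01] A. Chiu, G. Davida, B. Litow. Division in logspace-uniform NC¹. *RAIRO Theoretical Informatics and Applications* 35(3), 2001.

[Coo73] S. A. Cook. A hierarchy for nondeterministic time complexity. *J. Comput. Syst. Sci.* 7(4), 1973.

[FR74] M. J. Fischer, M. O. Rabin. Super-exponential complexity of Presburger arithmetic. In *Complexity of Computation*, SIAM-AMS Proceedings 7, 1974.

[HAB02] W. Hesse, E. Allender, D. A. M. Barrington. Uniform constant-depth threshold circuits for division and iterated multiplication. *J. Comput. Syst. Sci.* 65(4), 2002.

[HKOW09] C. Haase, S. Kreutzer, J. Ouaknine, J. Worrell. Reachability in succinct and parametric one-counter automata. In *Proc. CONCUR*, 2009.

[JLS08] M. Jurdziński, F. Laroussinie, J. Sproston. Model checking probabilistic timed automata with one or two clocks. *Logical Methods in Computer Science* 4(3:12), 2008.

[Lip78] L. Lipshitz. The Diophantine problem for addition and divisibility. *Trans. Amer. Math. Soc.* 235, 1978.

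[Lip81] L. Lipshitz. Some remarks on the Diophantine problem for addition and divisibility. *Bull. Soc. Math. Belg. Sér. B* 33(1), 1981.

[LM18] A. W. Lin, R. Majumdar. Quadratic word equations with length constraints, counter systems, and Presburger arithmetic with divisibility. In *Proc. ATVA*, 2018.

[LOW15] A. Lechner, J. Ouaknine, J. Worrell. On the complexity of linear arithmetic with divisibility. In *Proc. LICS*, 2015.

[MA78] K. L. Manders, L. Adleman. NP-complete decision problems for binary quadratics. *J. Comput. Syst. Sci.* 16(2), 1978.

[Pap94] C. H. Papadimitriou. *Computational Complexity*. Addison-Wesley, 1994.

[Rob49] J. Robinson. Definability and decision problems in arithmetic. *J. Symbolic Logic* 14(2), 1949.

[SM73] L. J. Stockmeyer, A. R. Meyer. Word problems requiring exponential time. In *Proc. STOC*, 1973.
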